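\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\T{\mathcal T}

\begin{document}

\title{The ordering theorem for log-gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every $\beta>0$ and every measure on the half-line the extremal infinite-volume log-gases are totally ordered, and that each of them is determined by one real number. Thus the chain structure that the de Branges ordering theorem gives to determinantal processes with the division property is present at all temperatures. We also obtain an existence theorem, a crossing theorem on the whole line, and number rigidity of all extremal log-gases.
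\end{abstract}

\maketitle

\section{Introduction}

Random matrices and random partitions lead to systems of $N$ particles on the line with the joint distribution
\begin{equation}\label{ens}
\frac1Z\prod_{i<j}|x_i-x_j|^\beta\prod_{i=1}^N d\mu(x_i),
\end{equation}
and to their limits as $N\to\infty$. For $\beta=2$ the limits include the determinantal processes with the sine, Bessel, Airy and discrete sine kernels. Each of these kernels projects onto a subspace $H$ with the \emph{division property}: if $f\in H$ vanishes at $p$, then $f/(x-p)\in H$. Under a growth condition, Bufetov \cite{Buf1,Buf2} deduced from this property that the conditional measure in an interval, given the exterior, again has the form (\ref{ens}) with $\beta=2$. The exterior particles multiply $\mu$ by their characteristic function raised to the power $\beta$. We call a process with such conditional measures a \emph{log-gas over $\mu$}.

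Bufetov and Romanov \cite{BR} proved that the division property implies integrability and analyticity of the kernel, and asked for a description of these subspaces by functional parameters. Romanov \cite{Rom} described them in terms of de Branges spaces. How many such spaces there are for a given $\mu$ is the subject of the ordering theorem of de Branges \cite[Theorem 35]{deBr}: two de Branges spaces isometrically contained in $L^2(\mu)$ are nested, provided the ratio of their structure functions is of bounded type and has no real zeros or poles. On the half-line this is the uniqueness part of Krein's theory of strings \cite{DM}. Nested subspaces give stochastically ordered determinantal processes \cite{Lyons,Gold}. So for $\beta=2$, once $\mu$ is fixed, a single real parameter remains.

For other values of $\beta$ there is no Hilbert space, and the classification results known to us concern the Lebesgue measure. Dereudre, Hardy, Lebl\'e and Ma\"\i da \cite{DHLM} showed that $\mathrm{Sine}_\beta$ is a log-gas and asked whether it is the only stationary one. Assiotis \cite{As} proved this under a finite energy condition, and Chabredier and Lebl\'e \cite{CL} under a bound on the number variance, building on \cite{EHL}. For $\beta=2$ see \cite{KM}, and \cite{MS} for the Bessel process. The proofs for general $\beta$ use translation invariance and the convexity of the energy in the positions of the particles. A general measure $\mu$ has neither feature.

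Our main result, Theorem \ref{order}, is that the ordering persists for all $\beta>0$ and all measures on the half-line. Any two extremal log-gases over the same measure can be coupled so that, for every $k$, the $k$-th particle of one lies to the left of the $k$-th particle of the other. The measure may be discrete or singular, and no growth condition is imposed on it. Theorem \ref{class} derives the classification: an extremal log-gas is determined by the mean of $\sum(1+x_k)^{-1}$. For measures of polynomial growth it also shows that the values of this parameter fill their natural range, up to gaps of bounded length.

On the whole line our result is weaker. By Theorem \ref{line}, two log-gases with commensurable counting functions can be coupled so that these functions cross at most once. We do not prove that the extremal log-gases on the whole line form a chain, and for large $\beta$ we do not expect it, since a half-filled lattice should crystallize in two ways. Finally, Corollary \ref{rigid} shows that every extremal log-gas on the line is number rigid in the sense of Ghosh and Peres \cite{GP}. Rigidity was known for de Branges processes under additional assumptions \cite{BS} and for $\mathrm{Sine}_\beta$ \cite{CN,DHLM}.

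The argument runs as follows. Take two independent samples and exchange their particles between consecutive zeros of the difference of the counting functions. The measure $\mu$ does not feel such exchanges, and what remains is an Ising model with inverse square interaction. This is a form of the cluster swapping of Sheffield \cite{Sh}. The inverse square interaction is the boundary trace of a planar Gaussian field, a fact used for integer-valued chains by Garban \cite{Gar}. The sign clusters of the field, studied by Lupu \cite{Lupu} and Lupu and Werner \cite{LW}, cannot cross. Hence only one sign can come from infinity along a half-line. The last step is in the spirit of Aizenman's work on the planar Ising model \cite{Aiz}.

Throughout, $\beta>0$ and $\mu$ is a Borel measure on $\R$ that is finite on bounded sets. The measure (\ref{ens}), when $0<Z<\infty$, is the \emph{$N$-particle ensemble over $\mu$}. A configuration is a locally finite set $X\subset\R$. We write $X(B)=\#(X\cap B)$, $X(\varphi)=\sum_{x\in X}\varphi(x)$ and, for finite $X$, $\Delta(X)=\prod_{x<x'}(x'-x)$. The indicator of $B$ is $\chi_B$. The $\sigma$-algebra generated by $X\setminus[-L,L]$ and $X([-L,L])$ is denoted by $\T_L$. It decreases with $L$.

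Fix continuous real functions $V_R$, $R>0$, the \emph{convergence factors}. A probability measure on configurations is a \emph{log-gas over $\mu$} if for every $L>0$ the following holds almost surely. The limit
\begin{equation}\label{weight}
\omega_L(y|X)=\lim_{R\to\infty}e^{-V_R(y)}\prod_{x\in X,\ L<|x|\le R}\Big|1-\frac yx\Big|^\beta
\end{equation}
exists uniformly on $[-L,L]$ and is positive there, and the law of $X\cap[-L,L]$ given $\T_L$ is the ensemble with $X([-L,L])$ particles over $\omega_L(\cdot|X)\chi_{[-L,L]}\,\mu$. For $V_R=0$ and the Lebesgue measure these are the canonical DLR equations of \cite{DHLM}. Non-zero factors are needed at a soft edge. Log-gases that we compare always have the same $\mu$ and the same $V_R$.

A log-gas is \emph{extremal} if it is trivial on $\T=\bigcap_L\T_L$. In that case $\E(F|\T_L)\to\E F$ almost surely and in $L^2$ for every square integrable $F$. Every log-gas is in a unique way a mixture of extremal ones, namely of its conditional measures given $\T$ \cite{Dyn}.

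\section{Exchange of particles and ordering}

For a configuration bounded from below let $n_X(t)=X((-\infty,t])$. Number its points $x_1<x_2<\dots$, with $x_k=+\infty$ if there are fewer than $k$ of them. We write $P\preceq Q$ if there is a coupling of $X\sim P$ and $Y\sim Q$ with $n_X\le n_Y$, that is, with $y_k\le x_k$ for all $k$.

\begin{theorem}\label{order}
Let $P$ and $Q$ be extremal log-gases over $\mu$, concentrated on configurations bounded from below. Assume that for independent samples $X\sim P$, $Y\sim Q$ the function $h=n_Y-n_X$ satisfies
\begin{equation}\label{poisson}
\int_\R\frac{|h(t)|}{1+t^2}\,dt<\infty\quad\text{almost surely}.
\end{equation}
Then $P\preceq Q$ or $Q\preceq P$.
\end{theorem}

\begin{remark}\label{auto}
If $V_R=0$, then the existence of a positive limit in (\ref{weight}) means that $\sum_{x>1}1/x<\infty$, and (\ref{poisson}) holds automatically. Thus all extremal log-gases over a measure on a half-line are comparable. With convergence factors, the theorem orders all extremal log-gases whose counting functions differ from a given function, for instance from $\max(t,0)^{3/2}$, by a function satisfying (\ref{poisson}).
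\end{remark}

We begin with the reduction to an Ising model. Let $X$ and $Y$ be independent log-gases over $\mu$. Let $h$ be the right-continuous step function with jumps $+1$ on $Y\setminus X$ and $-1$ on $X\setminus Y$. We normalize it by $h(-\infty)=0$ in Theorem \ref{order}, and by $h(0-)=0$ on the whole line. Put $a=|h|$ and
\begin{equation}\label{J}
J(S,T)=\beta\int_S\int_T\frac{a(s)a(t)}{(t-s)^2}\,dt\,ds .
\end{equation}
The connected components of $\{a>0\}$ are called \emph{blocks}. They are separated by intervals of positive length, and $h$ has a constant sign $\sigma_B$ on each block $B$. The pair $(X,Y)$ is determined by $a$, $X\cap Y$ and these signs. Given $n>0$, call a block \emph{free} if it lies in $[-n,n]$, and \emph{fixed} otherwise. The \emph{data} consist of $a$, $X\cap Y$ and the signs of the fixed blocks.

\begin{lemma}\label{ising}
Assume (\ref{poisson}). Given the data, the signs of the free blocks have probabilities proportional to $\exp(-\sum J(B,B'))$. The sum is over unordered pairs of blocks of opposite signs, at least one of which is free.
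\end{lemma}

\begin{proof}
Reversing the sign of a free block means exchanging the particles of $X$ and $Y$ in its closure. This changes neither the data, nor the configurations outside $[-n,n]$, nor the numbers of particles inside. As long as the relative order of the particles is fixed, the exchange is a permutation of coordinates, so it preserves the product of the measures $\mu$. The required probabilities are therefore proportional to the product of the conditional densities of $X$ and $Y$ in $[-n,n]$. The convergence factors are also unaffected by exchanges. Hence the ratio of two such probabilities is the limit, as $R\to\infty$, of the corresponding ratio of the values of
\[
\Delta(X\cap[-R,R])^\beta\,\Delta(Y\cap[-R,R])^\beta .
\]
Up to a term independent of the signs, the logarithm of this expression is
\[
\frac\beta2\sum_{-R\le z<z'\le R}\epsilon_z\epsilon_{z'}\log(z'-z),
\]
where $\epsilon_z$ is the jump of $h$ at $z$. Pairs in the closure of one block contribute a constant. For a free block $B$ and $t\notin\overline B$, integration by parts gives
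\[
U(t):=\sum_{z\in\overline B}\epsilon_z\log|t-z|=\int_B\frac{h(s)}{t-s}\,ds .
\]
Integrating by parts once more, we find
\[
\sum_{z\in[-R,R]\setminus\overline B}\epsilon_zU(z)=\int_B\int_{[-R,R]\setminus B}\frac{h(s)h(t)}{(t-s)^2}\,dt\,ds+O\Big(\frac{a(R)+a(-R)+1}R\Big).
\]
By (\ref{poisson}) the integral converges absolutely as $R\to\infty$, and the error tends to zero along some sequence. The same computation applies to the interaction of two free blocks. We obtain the weight $\exp(\frac12\sum\sigma_B\sigma_{B'}J(B,B'))$, with the sum over unordered pairs containing a free block. It is proportional to the stated one.
\end{proof}

The next proposition is deterministic. Let $a\ge0$ be a step function with finitely many blocks, which are bounded non-degenerate intervals at positive distances from one another. For a choice $\sigma$ of signs set
\[
W(\sigma)=\exp\Big(-\sum_{\{B,B'\}:\ \sigma_B\ne\sigma_{B'}}J(B,B')\Big).
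\]
We consider partitions $\pi$ of the set of blocks and identify each class with the union of its blocks. A partition is \emph{non-crossing} if there are no points $s_1<s_2<s_3<s_4$ with $s_1,s_3$ in one class and $s_2,s_4$ in another. We write $\pi\sim\sigma$ if $\sigma$ is constant on each class. A class \emph{jumps from $S$ to $T$} if it is contained in $S\cup T$ and meets both sets.

\begin{proposition}\label{planar}
There is a probability measure $w$ on non-crossing partitions such that for every $\sigma$:
\begin{enumerate}
\item $w\{\pi:\pi\sim\sigma\}=W(\sigma)$;
\item if $S$ and $T$ are Borel sets at positive distance, then under $w(\,\cdot\,|\,\pi\sim\sigma)$ the probability that some class jumps from $S$ to $T$ is at most $J(S,T)$.
\end{enumerate}
The measure $w$ can be chosen as a Borel function of the numbers $J(B,B')$.
\end{proposition}

\begin{proof}
A class that jumps consists of blocks each of which lies in $S$ or in $T$. So in (2) we may assume that $S$ and $T$ are disjoint unions of blocks. Then (1) and (2) are finitely many linear conditions on $w$, and the solution of least Euclidean norm is a Borel choice. It remains to find one solution.

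\emph{A planar field.} Let $\Gamma$ be a large box of the lattice $\delta\Z^2$ in the upper half-plane, whose lower side lies on $\R$ and contains the blocks. We keep only the edges having an interior endpoint. Put $\phi_u=\sigma_Ba(u)$ at vertices $u$ of a block $B$, and $\phi_u=0$ at the other boundary vertices. With $\kappa=\pi\beta/2$ define
\[
Z(\sigma)=\int\exp\Big(-\frac\kappa2\sum_{uv\text{ edge}}(\phi_u-\phi_v)^2\Big)\prod_{u\text{ interior}}d\phi_u .
\]
For vertices $u,v$ of the lower side let $c_{uv}$ be the Green function of the interior Dirichlet Laplacian, evaluated at the interior neighbours of $u$ and $v$. It is the probability that the simple random walk started at the neighbour of $u$ leaves the interior at $v$. Write
\[
J_\Gamma(S,T)=2\kappa\sum_{u\in S,\ v\in T}c_{uv}\,a(u)a(v).
\]
Gaussian integration gives
\begin{equation}\label{gauss}
\frac{Z(\sigma)}{Z(+)}=\exp\Big(-\sum_{\{B,B'\}:\ \sigma_B\ne\sigma_{B'}}J_\Gamma(B,B')\Big).
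\end{equation}
As the box grows, $c_{uv}$ tends to the discrete Poisson kernel of the half-plane. The latter is asymptotic to $\delta^2/(\pi|u-v|^2)$ as $|u-v|/\delta\to\infty$, see \cite[Section 8.1]{LL}. Hence $J_\Gamma(B,B')\to J(B,B')$ along a suitable sequence of boxes with $\delta\to0$. By compactness it suffices to prove (1) and (2) with $J_\Gamma$ in place of $J$.

\emph{Proof of} (1). Write the weight of an edge as
\[
e^{-\kappa(\phi_u-\phi_v)^2/2}=q_{uv}+p_{uv}\chi_{\{\phi_u\phi_v>0\}},
\]
where
\[
q_{uv}=e^{-\kappa(|\phi_u|+|\phi_v|)^2/2},\qquad p_{uv}=e^{-\kappa(|\phi_u|-|\phi_v|)^2/2}-q_{uv}\ge0 .
\]
Expand the product over the edges, and call an edge \emph{open} if the second term is chosen. We get a finite measure of mass $Z(\sigma)$ on pairs consisting of a field and a set of open edges. Define clusters by means of open edges, regarding the vertices of each block as joined. The clusters induce a partition $\pi$ of the blocks. It is non-crossing, because paths in a half-plane that join interlacing pairs of boundary points must meet.

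Fix $|\phi|$ and the open edges, and sum over the signs of the interior values. The result is zero unless $\pi\sim\sigma$, and otherwise it does not depend on $\sigma$. So $Z(\sigma)=\sum_{\pi\sim\sigma}w'(\pi)$ with $w'\ge0$ independent of $\sigma$. By (\ref{gauss}), the measure $w=w'/Z(+)$ satisfies (1).

\emph{Proof of} (2). Normalize the measure of mass $Z(\sigma)$ just constructed. Under it $\pi$ has the law $w(\,\cdot\,|\,\pi\sim\sigma)$. Let $S_+$ and $T_+$ be the unions of the positive blocks in $S$ and in $T$. Let $D$ be the union of the clusters of all the other blocks. A positive class that jumps from $S$ to $T$ joins $S'=S_+\setminus D$ to $T'=T_+\setminus D$ outside $D$.

Condition on $D$, and on the field and the open edges in $D$. All edges leaving $D$ are closed. Such an edge $uv$ with $v\in D$ has weight proportional to $e^{-\kappa\phi_u^2/2}e^{-\kappa|\phi_v||\phi_u|}$. For $b\ge0$ the function $e^{-b|x|}$ is a mixture of the functions $e^{-\lambda x^2}$, $\lambda\ge0$, since $e^{-b\sqrt r}$ is completely monotone in $r$. The conditional law outside $D$ is thus a mixture of models of the same kind on $\Gamma\setminus D$, with zero boundary values on $D$ and with additional factors $e^{-\lambda_u\phi_u^2}$.

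In each of these models the only non-zero boundary values are the positive ones on $S'\cup T'$. The expansion in the proof of (1) shows that the probability that $S'$ and $T'$ are not joined equals $Z'(+,-)/Z'(+,+)$. Here $Z'$ is the partition function of the model, with the indicated signs on $S'$ and $T'$. As in (\ref{gauss}), this ratio is $e^{-J'(S',T')}$, where $J'$ is formed with the Green function of the new model. Removing $D$ and adding the $\lambda_u$ only kills the random walk, so $J'\le J_\Gamma$.

A positive class therefore jumps with probability at most $J_\Gamma(S_+,T_+)$. Adding the same bound for negative classes, we obtain (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{order}]
Let $F(X)\in[0,1]$ be a non-decreasing Borel function of the restriction of $n_X$ to some half-line $(-\infty,L_0]$. Put $G=F(Y)-F(X)$. It suffices to prove that either $\E G\ge0$ for all such $F$, or $\E G\le0$ for all such $F$. Indeed, consider a continuous function on $[-\infty,\infty]^{\mathbb N}$ with values in $[0,1]$ that is non-increasing in each $x_k$. Replacing $x_k$ by $\min(x_k,L_0)$ shows that it is a pointwise limit of functions $F$ as above. By Strassen's theorem \cite[Theorem II.2.4]{Lig}, an inequality between the expectations of all these functions gives a monotone coupling.

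\emph{Step 1: two events in the exterior.} Let $L\ge1$ and $\varepsilon=1/L$. By (\ref{poisson}) we can choose successively non-random numbers $L<R<n<n'$ so that the following event $\mathcal G$ has probability at least $1-\varepsilon$: the function $a$ vanishes on $(-\infty,-n)$, and
\begin{multline}\label{small}
J\big((-\infty,L],(R,\infty)\big)+J\big((L,R],(n,\infty)\big)\\+J\big((-\infty,n],[n',\infty)\big)\le\varepsilon .
\end{multline}
The event $\mathcal G$ depends only on $a$. On $\mathcal G$ the fixed blocks are those meeting $(n,\infty)$.

Apply Proposition \ref{planar} to $a\chi_{(L,n')}$. Given $(X,Y)$, sample $\pi$ from $w(\,\cdot\,|\,\pi\sim\sigma)$, where $\sigma$ is the sign of $h$. Call a class \emph{frozen} if it meets $(n,n')$. Let $A_+$ be the event that no negative frozen class meets $(L,R]$. Let $A_-$ be the event that no positive frozen class meets $(L,R]$.

If neither event occurs, then two distinct classes meet both $(L,R]$ and $(n,n')$. They cannot both meet $(R,n]$. Otherwise we could choose $s_1<s_2$ in $(L,R]$ from different classes, then $s_3\in(R,n]$ from the class of $s_1$ and $s_4>n$ from the class of $s_2$, and this would be a crossing. So one of the two classes jumps from $(L,R]$ to $(n,n')$. By Proposition \ref{planar}(2) and (\ref{small}),
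\begin{equation}\label{either}
\mathbb P(A_+)+\mathbb P(A_-)\ge1-2\varepsilon .
\end{equation}

\emph{Step 2: the sign of $G$ on these events.} Let $L\ge L_0$. Condition on the data and on $\pi$, and suppose that $\mathcal G$ occurs. The signs of the frozen classes are then known, and so is the occurrence of $A_\pm$. The remaining variables are the signs of the other classes and of the blocks contained in $(-\infty,L]$.

To find their law, multiply the weight of Lemma \ref{ising} by the conditional probability $w(\pi)\chi_{\{\pi\sim\sigma\}}/W(\sigma)$ of $\pi$. The interaction inside $(L,n')$ cancels. We are left with a weight proportional to $e^{-H_0-H_1}$. Here $H_0$ and $H_1$ are integrals of $\beta a(s)a(t)(t-s)^{-2}$ over pairs $s<t$ at which $h$ has opposite signs. For $H_0$ we integrate over $s\le L$, $t\le R$. For $H_1$ we integrate over $s\le L$, $t>R$ and over $L<s\le n$, $t\ge n'$. By (\ref{small}) we have $0\le H_1\le\varepsilon$, so dropping $H_1$ changes the conditional mean of $G$ by at most $e^\varepsilon-1\le2\varepsilon$.

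The weight $e^{-H_0}$ defines a finite ferromagnetic Ising model. The only frozen signs that enter $H_0$ or $G$ belong to classes meeting $(L,R]$, and on $A_+$ they are all positive. For given data, $G$ is an increasing function of the signs of the blocks meeting $(-\infty,L]$, and it is odd under the reversal of all these signs. By the FKG inequality, its mean with positive frozen signs is at least its mean with negative frozen signs. The two means are opposite numbers, so the first is non-negative. The same argument applies to $A_-$. Allowing for the complement of $\mathcal G$, we get
\begin{equation}\label{sign}
\E(G\chi_{A_+})\ge-3\varepsilon,\qquad \E(G\chi_{A_-})\le3\varepsilon .
\end{equation}

\emph{Step 3: extremality.} The conditional probabilities of $A_\pm$ given $(X,Y)$ depend only on the restriction of $h$ to $(L,\infty)$. Hence they are measurable with respect to $\T_L\otimes\T_L$. Since $P$ and $Q$ are extremal,
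\[
\E(G|\T_L\otimes\T_L)=\E(F(Y)|\T_L)-\E(F(X)|\T_L)\longrightarrow\E G
\]
in $L^1$ as $L\to\infty$. Thus $\E(G\chi_{A_\pm})=\mathbb P(A_\pm)\,\E G+o(1)$.

By (\ref{either}), one of the two probabilities $\mathbb P(A_\pm)$ is at least $1/3$ along a sequence $L\to\infty$. The events $A_\pm$ do not depend on $F$. If this happens for $A_+$, then (\ref{sign}) gives $\E G\ge0$ for every $F$. If it happens for $A_-$, then $\E G\le0$ for every $F$.
\end{proof}

On the whole line two signs can come from infinity, one from each side. The outcome is an analogue, at positive temperature, of the crossing lemma for ground states of particle chains \cite{ALD}. Recall that $h$ is now normalized by $h(0-)=0$.

\begin{theorem}\label{line}
Let $P$ and $Q$ be log-gases over a measure $\mu$ on $\R$, whose independent samples satisfy (\ref{poisson}). Then there is a coupling of $P$ and $Q$ under which $h$ almost surely changes sign at most once.
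\end{theorem}

\begin{proof}
Take independent samples $X,Y$. Given $R\ge1$ and $\varepsilon=1/R$, choose $R<n<n'$ so that, with probability at least $1-\varepsilon$,
\[
J\big([-R,R],\{|t|>n\}\big)+J\big([-n,n],\{|t|\ge n'\}\big)\le\varepsilon .
\]
Sample $\pi$ as before, now for the function $a\chi_{(-n',n')}$. Call a class frozen if it meets $T=\{n<|t|<n'\}$.

Condition on the data and on $\pi$. On the above event, the computation of Step 2 shows that the signs of the non-frozen classes have a weight $e^{-H}$ with $0\le H\le\varepsilon$. Reversing all these signs therefore changes the law of $(X,Y)$ by at most $3\varepsilon$ in total variation. Let $Y^*$ be the second configuration after the reversal. For the pair $(X,Y^*)$ the difference of the counting functions, $h^*$, vanishes on the non-frozen classes and equals $h$ elsewhere.

Suppose that $h^*$ has alternating signs at points $s_1<s_2<s_3$ of $[-R,R]$. These points lie in frozen classes, and the class of $s_2$ differs from the other two. If the class of $s_2$ met $(R,n]$, it would cross the class of $s_3$, which meets $T$. If it met $[-n,-R)$, it would cross the class of $s_1$. So it jumps from $[-R,R]$ to $T$. By Proposition \ref{planar}(2) this has probability at most $2\varepsilon$.

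Label each configuration so that $x_0<0\le x_1$, with missing points placed at $\pm\infty$. The laws of $(X,Y^*)$ are then measures on a compact space of pairs of sequences. Any weak limit point as $R\to\infty$ is a coupling of $P$ and $Q$. Two changes of sign can always be witnessed by three rational points that carry no particles. For three given points this is an open event, so it has probability zero in the limit.
\end{proof}

\section{The parameter of the chain and rigidity}

For configurations and measures on $[0,\infty)$ put
\[
M(X)=\sum_{x\in X}\frac1{1+x},\qquad t_\mu=\sum_{x\in\operatorname{supp}\mu}\frac1{1+x}\in[0,\infty].
\]

\begin{theorem}\label{class}
Let $\mu$ be a measure on $[0,\infty)$ and let $V_R=0$.
\begin{enumerate}
\item The number $t(P)=\E_PM$ is finite for every extremal log-gas $P$ over $\mu$. The map $P\mapsto t(P)$ is an order isomorphism of the set of these log-gases onto a subset $T_\mu$ of $[0,t_\mu]$. Every log-gas over $\mu$ has a unique representation $\int P_t\,d\lambda(t)$, where $t(P_t)=t$ and $\lambda$ is a probability measure on $T_\mu$.
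\item Assume that $\int(1+x)^{-A}d\mu(x)<\infty$ for some $A>0$. Then every point of $[0,t_\mu)$ lies within a distance $C_\beta$ of $T_\mu$, where $C_\beta$ depends only on $\beta$.
\end{enumerate}
\end{theorem}

Gaps in $T_\mu$ do occur. If $\mu$ has compact support, then the extremal log-gases are the finite ensembles.

The proof uses a bound on fluctuations that does not depend on the measure. We derive it from the following discrete Pr\'ekopa--Leindler inequality of Halikias, Klartag and Slomka \cite[Theorem 1.2]{HKS}. If non-negative functions $f_1,\dots,f_4$ on $\Z^d$ satisfy
\begin{equation}\label{hks}
f_1(u)f_2(v)\le f_3\Big(\Big\lfloor\frac{u+v}2\Big\rfloor\Big)f_4\Big(\Big\lceil\frac{u+v}2\Big\rceil\Big),\qquad u,v\in\Z^d,
\end{equation}
then $\sum f_1\sum f_2\le\sum f_3\sum f_4$. The passage from such inequalities to concentration goes back to Maurey \cite{Mau}.

For an absolutely continuous function $\varphi$ on $\R$ vanishing at $\pm\infty$ set
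\[
[\varphi]^2=\int\varphi'(s)^2(1+s^2)\,ds,\qquad K(\varphi)=\exp\big(\sqrt\pi\,[\varphi]+[\varphi]^2/\beta\big).
\]

\begin{lemma}\label{conc}
Let $X$ and $Y$ be ensembles over the same measure, with $N$ and $N'$ particles, where $|N-N'|\le1$. Then
\begin{equation}\label{twoexp}
\E e^{-X(\varphi)}\,\E e^{Y(\varphi)}\le K(\varphi).
\end{equation}
The same bound holds if $X$ and $Y$ are samples of one extremal log-gas and $X(|\varphi|)<\infty$ almost surely. In this case $\operatorname{Var}X(\varphi)\le2K(\varphi)$.
\end{lemma}

\begin{proof}
By truncation and weak approximation we may assume that the measure has $d<\infty$ atoms and no other mass. A configuration is then encoded by the values of its counting function at the atoms, which form a vector in $\Z^d$.

For configurations $X,Y$ let $X',Y'$ have the counting functions $\lfloor(n_X+n_Y)/2\rfloor$ and $\lceil(n_X+n_Y)/2\rceil$. They are obtained by listing the points of $X$ and $Y$ together in increasing order, with multiplicity, and dealing them out alternately. Thus $X'$ and $Y'$ are configurations with $N$ and $N'$ points in some order, and the product of the masses of the occupied atoms is unchanged.

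For $X\subset(-R,R)$ with $N$ points we have, as $R\to\infty$,
\begin{align*}
\iint_{-R<s<t<R}\binom{X((s,t])}2\frac{ds\,dt}{(t-s)^2}
&=\sum_{i<j}\log\frac{(R+x_j)(R-x_i)}{2R(x_j-x_i)}\\
&=-\log\Delta(X)+\binom N2\log\frac R2+o(1).
\end{align*}
If $X$ and $Y$ have $k$ and $l$ points in $(s,t]$, then $X'$ and $Y'$ have $\lfloor\frac{k+l}2\rfloor$ and $\lceil\frac{k+l}2\rceil$ points there, in some order. This lowers the sum of the two binomial coefficients by $\lfloor(k-l)^2/4\rfloor$. With $h=n_Y-n_X$ and $D(s,t)=\lfloor(h(s)-h(t))^2/4\rfloor$ we conclude that
\[
c:=\log\frac{\Delta(X')\Delta(Y')}{\Delta(X)\Delta(Y)}=\iint_{s<t}\frac{D(s,t)}{(t-s)^2}\,ds\,dt .
\]
Since $\int\varphi'=0$ and $|h(s)-h(t)|\le1+2\sqrt{D(s,t)}$, the Cauchy--Schwarz inequality gives
\begin{align*}
Y(\varphi)-X(\varphi)&=-\frac12\int_\R\int_{-1}^1\varphi'(s)\big(h(s)-h(t)\big)\,dt\,ds\\
&\le\int|\varphi'|+\sqrt{2c}\,\Big(\int_\R\int_{-1}^1\varphi'(s)^2(s-t)^2\,dt\,ds\Big)^{1/2}\\
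&\le\sqrt\pi\,[\varphi]+2[\varphi]\sqrt c\ \le\ \log K(\varphi)+\beta c .
\end{align*}
So (\ref{hks}) holds for the following functions. We take for $f_1$ and $f_2$ the unnormalized weights of the two ensembles, multiplied by $e^{-X(\varphi)}$ and $e^{Y(\varphi)}$. We take for $f_3$ and $f_4$ the unnormalized weights of the ensembles with $\min(N,N')$ and $\max(N,N')$ particles, multiplied by $K(\varphi)^{1/2}$. This proves (\ref{twoexp}).

For a log-gas we obtain $\E(e^{-X(\varphi)}|\T_L)\,\E(e^{X(\varphi)}|\T_L)\le K(\varphi)$, because the contributions of the exterior particles cancel. If the log-gas is extremal, truncate both exponentials, let $L\to\infty$, and remove the truncation. This gives (\ref{twoexp}). By Jensen's inequality $\E e^{\pm(X(\varphi)-\E X(\varphi))}\le K(\varphi)$, and the variance bound follows from $e^x+e^{-x}\ge x^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{class}]
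We have $M(X)=X(\varphi)$ with $\varphi(s)=(1+|s|)^{-1}$, and $[\varphi]^2\le2$. Put $C_\beta^2=2K(\varphi)$.

(1) By Remark \ref{auto}, $M<\infty$ almost surely, so $t(P)<\infty$ by Lemma \ref{conc}. By Theorem \ref{order}, any two extremal log-gases are comparable. If $P\preceq Q$, then $M(X)\le M(Y)$ under the monotone coupling, with equality only when $X=Y$. Hence $t(P)<t(Q)$ unless $P=Q$. The last assertion is the decomposition into extremal log-gases, indexed by $t$.

(2) Let $0\le t<t_\mu$. It suffices to find a log-gas with $\E M=t$ and $\operatorname{Var}M\le C_\beta^2$. Indeed, the parameter $\E(M|\T)$ of its extremal component then has mean $t$ and variance at most $C_\beta^2$.

Let $\mu_n$ be the restriction of $\mu$ to $[0,n]$. The mean of $M$ in the $N$-particle ensemble over $\mu_n$ is zero for $N=0$. For large $n$ it exceeds $t$ for some $N$. So a mixture $X_n$ of two ensembles with consecutive numbers of particles has $\E M(X_n)=t$. Lemma \ref{conc} gives $\E e^{-M(X_n)}\E e^{M(X_n)}\le K(\varphi)$, whence $\operatorname{Var}M(X_n)\le C_\beta^2$. Set
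\[
f_n(z)=\prod_{x\in X_n}\frac{x-z}{x+1}.
\]
Then $f_n(-1)=1$, $f_n'(-1)=-M(X_n)$ and $|f_n(z)|\le e^{|z+1|M(X_n)}$.

We now use division by a linear factor, as in the case $\beta=2$. Moving a particle from $x$ to $y$ multiplies $\Delta(X_n)$ by $|f_n(y)/((y-x)f_n'(x))|$. Consider
\[
S_n=\sum_{x\in X_n}\frac1{(1+x)^A}\int\Big|\frac{f_n(y)}{(y-x)f_n'(x)}\Big|^\beta\frac{d\mu_n(y)}{1+y}.
\]
Interchanging the variables $x$ and $y$ in the integral defining $\E S_n$, we get
\[
\E S_n\le\E M(X_n)\int(1+x)^{-A}d\mu(x).
\]
Hence the pairs $(f_n,S_n)$ are tight. By Skorokhod's theorem we may assume that, along a subsequence, $S_n$ is bounded and $f_n\to f$ locally uniformly, almost surely. Then $X_n$ converges to the zero set $X$ of $f$, counted with multiplicity, and
\[
f(z)=e^{-b(z+1)}\prod_{x\in X}\frac{x-z}{x+1},\qquad b=\lim M(X_n)-M(X)\ge0 .
\]

We claim that $b=0$. If $X\supset\operatorname{supp}\mu$, then $M(X)\ge t_\mu\ge M(X_n)$, and the claim follows. Otherwise, for large $n$, the functions $|f_n|$ are uniformly bounded from below on some bounded interval of positive $\mu$-measure. The boundedness of $S_n$ then gives
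\[
|f_n'(x)|\ge c\,(1+x)^{-k},\qquad x\in X_n,
\]
with an integer $k\ge1+A/\beta$ and a random $c>0$ independent of $n$. Let $p(z)=(z+1)\cdots(z+k+1)$, and expand $1/(pf_n)$ in partial fractions. The moduli of the residues on $X_n$ sum to at most $M(X_n)/c$. The other residues are bounded, since $f_n\ge1$ on $(-\infty,-1]$. So $1/(pf_n)$ is bounded on the line $\operatorname{Im}z=1$, uniformly in $n$, and $|f(x+i)|\ge c'(1+x)^{-k-1}$ for $x>0$. On the other hand, a product of genus zero is at most $e^{o(|z|)}$, so $|f(x+i)|\le e^{-bx+o(x)}$. This proves the claim.

Next let $L$ be such that almost surely $L\notin X$. Only countably many $L$ are excluded. For $n\ge L$ the conditional law of $X_n\cap[0,L]$ given $\T_L$ is the ensemble over
\[
|f_n(y)|^\beta\prod_{x\in X_n\cap[0,L]}|y-x|^{-\beta}\,d\mu(y),\qquad y\in[0,L].
\]
Since $b=0$, these weights converge uniformly to a positive multiple of $\omega_L(y|X)$. The number of particles in $[0,L]$ is eventually constant. It does not exceed the number of points in the support of $\mu|_{[0,L]}$, so the limiting normalizing constant is positive. The conditional laws therefore converge almost surely to the one prescribed for a log-gas. Testing against bounded continuous functions, we see that $X$ has this conditional law. In particular, $X$ has no multiple points. The property for large $L$ implies it for smaller $L$, so $X$ is a log-gas over $\mu$.

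Finally, $M(X_n)\to M(X)$ almost surely and the variances are bounded by $C_\beta^2$. Hence $\E M(X)=t$ and $\operatorname{Var}M(X)\le C_\beta^2$.
\end{proof}

\noindent\textbf{Example.} Let $d\mu=x^\alpha dx$ on $[0,\infty)$ with $\alpha>-1$, and let $V_R=0$. By Theorem \ref{class}(2) there is a non-empty extremal log-gas $P$. It has infinitely many particles, because an ensemble with a fixed number of particles in $[0,L]$ escapes to infinity as $L\to\infty$. The dilations of $P$ are extremal log-gases over $\mu$. Their parameters $\E_P\sum(1+\lambda x_k)^{-1}$, $\lambda>0$, run through $(0,\infty)$. By Theorem \ref{class}(1), every log-gas over $\mu$ is a mixture of dilations of the single process $P$ and of the empty configuration. This is a hard edge counterpart of the uniqueness theorems of \cite{As,CL}, and it needs no assumption on the energy or on the number variance.

\medskip

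Lemma \ref{conc} is not restricted to the half-line. Combined with the method of \cite{GP}, it gives rigidity in general.

\begin{corollary}\label{rigid}
Let $X$ be an extremal log-gas over an arbitrary measure on $\R$. For every bounded Borel set $B$ the number $X(B)$ is almost surely a measurable function of $X\setminus B$.
\end{corollary}

\begin{proof}
Take a smooth compactly supported function $\varphi$ equal to $1$ on $[-1,1]$. Put $\varphi_R=\varphi(\cdot/R)$ and $F_R=X(\varphi_R)-\E X(\varphi_R)$. A dilation of an extremal log-gas is an extremal log-gas over the dilated measure. So, by Lemma \ref{conc}, the family $F_R$ is bounded in $L^2$.

For $R\ge L$ the variable $F_R$ is $\T_L$-measurable. Hence for every $G\in L^2$,
\[
|\E(F_RG)|\le\|F_R\|_2\,\|\E(G|\T_L)-\E G\|_2 .
\]
By extremality $F_R\to0$ weakly as $R\to\infty$. Mazur's lemma provides convex combinations of the variables $F_R$, with $B\subset[-R,R]$, that tend to zero in $L^2$. Each of these combinations is the sum of $X(B)$ and a function of $X\setminus B$. Thus $X(B)$ is a limit in $L^2$ of functions of $X\setminus B$.
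\end{proof}

\end{document}
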